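\documentclass[12pt]{amsproc}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Aut}{{\rm Aut}}
\newcommand{\GF}{{\rm GF}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\ol}{\overline}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title[Transfer without automorphisms]{Transfer without automorphisms: the $2$-groups that contain a difference set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The combinatorial transfer theorem of Swartz, Davis, Polhill, and Smith moves a difference set $D$ from a group $G$ to certain subgroups of $\Aut(G)_D \ltimes G$. For difference sets in $2$-groups, we replace its hypotheses by a condition that is necessary and sufficient and that applies to every group of the same order as $G$. We prove that (1) a group of order $2^{2m}$ contains a Hadamard difference set if and only if it has no cyclic or dihedral quotient of order $2^{m+2}$, and (2) a group of order $2^{2r+1}$ and exponent at most $2^r$ contains a semiregular relative difference set relative to each of its central subgroups of order $2$. The first result was previously known for groups of order at most $256$. It shows that the necessary conditions of Turyn and Dillon are sufficient, which answers a question of Applebaum et al.
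\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group of order $v$. A \textit{$(v,k,\lambda)$-difference set} (DS) in $G$ is a $k$-subset $D$ whose quotients $d_1d_2^{-1}$ cover each nonidentity element $\lambda$ times; it is \textit{nontrivial} if $1<k<v-1$. If $U$ is a subgroup of order $u$ and index $n$, an \textit{$(n,u,k,\lambda)$-relative difference set} (RDS) relative to $U$ is a $k$-subset whose quotients of distinct elements miss $U$ and cover each element of $G \setminus U$ exactly $\lambda$ times. By a theorem of Mann \cite{Mann}, a nontrivial DS in a $2$-group has the \textit{Hadamard} parameters
\[ (2^{2m},\ 2^{2m-1} \pm 2^{m-1},\ 2^{2m-2} \pm 2^{m-1}), \]
where the two signs correspond to complementary sets.

Two obstructions are known. A group of order $2^{2m}$ has no Hadamard DS if it has a quotient of order $2^{m+2}$ that is cyclic (Turyn \cite{Turyn}) or dihedral (Dillon \cite{Dillon}). Kraemer \cite{Kraemer} proved that there is no other obstruction in abelian groups. Extending work of Dillon and Drisko \cite{Drisko}, Applebaum et al.\ \cite{Applebaum} found a DS whenever there is a normal abelian subgroup of index $2^j$, rank $j$, and exponent at most $2^{m-j+1}$, where $2 \le j \le m$. Particular groups of large exponent were treated in \cite{DavisIiams, DavisSmith, LieblerSmith}. With the help of extensive computation, the two obstructions were shown to be the only ones for $m \le 4$, and \cite[Section 1]{Applebaum} asks whether this holds for all $m$.

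Swartz, Davis, Polhill, and Smith \cite[Theorem 1.1]{SDPS} approach nonabelian groups by \textit{combinatorial transfer}. They start with a DS or partial difference set (PDS) $D$ in $G$ and a subgroup $\calG$ of $\Aut(G)_D \ltimes G$ with $|\calG| = |G|$. Under a normality condition and a transitivity condition, they obtain a set with the same parameters in $\calG$. They prove an analogue for RDSs \cite[Theorem 1.2]{SDPS}, and they ask which groups of order $1024$ their method can reach \cite[Section 9, (8)]{SDPS}. Huczynska, McCartney, and Williams \cite{HMW} have since given a transfer method for a wider range of difference structures in groups of the form $G \rtimes C_2$. In both papers, the groups that can be reached depend on the symmetries of the initial set.

Our main result is that, for DSs in $2$-groups, every hypothesis relating $\calG$ to $G$ and $D$ can be dropped, other than $|\calG| = |G|$. Only the two classical obstructions remain.

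\begin{thm}
\label{thm:main}
Let $G$ be a $2$-group containing a nontrivial DS $D$, write $|G| = 2^{2m}$, and let $\calG$ be any group with $|\calG| = |G|$. Then, $\calG$ contains a DS with the same parameters as $D$ if and only if
\begin{itemize}
 \item[(i)] $\calG$ has no cyclic quotient of order $2^{m+2}$, and
 \item[(ii)] $\calG$ has no dihedral quotient of order $2^{m+2}$.
\end{itemize}
\end{thm}

Since $C_2^{2m}$ contains a nontrivial DS for every $m \ge 2$, this determines all $2$-groups that contain one and answers the question of \cite{Applebaum} affirmatively. For example, a group of order $1024$ contains a $(1024,496,240)$-DS exactly when it has no cyclic or dihedral quotient of order $128$. In contrast to \cite{SDPS}, we preserve the parameters of $D$ and not its design, and we make no claim about PDSs or about groups of other orders.

The proof relies on a companion result for RDSs, which is known for abelian groups (see \cite{DavisJedwab}).

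\begin{thm}
\label{thm:RDS}
Let $P$ be a group of order $2^{2r+1}$, where $r \ge 1$, satisfying one of the following:
\begin{itemize}
 \item[(i)] $P$ has exponent at most $2^r$, or
 \item[(ii)] $P$ has exponent $2^{r+1}$, and $x^{2^{r-1}}$ is central for some $x$ of order $2^{r+1}$.
\end{itemize}
Then, $P$ contains a $(2^{2r}, 2, 2^{2r}, 2^{2r-1})$-RDS relative to each central subgroup of order $2$.
\end{thm}

The method rests on the fact that, with few exceptions, a $2$-group has a normal \textit{four-subgroup} $A \cong C_2 \times C_2$. If $A$ is central, solutions can be lifted from two smaller groups. If $A$ is not central, Golay's recursion for complementary sequences gives a solution directly, whatever the rest of the group looks like. The remaining work is to make the supports of these solutions tile the group. The steps are as follows:
\begin{itemize}
 \item[(1)] We give the two constructions (Section \ref{sect:perfect}).
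 \item[(2)] We describe $2$-groups that have a large cyclic subgroup (Section \ref{sect:structure}).
 \item[(3)] We prove Theorem \ref{thm:RDS}, which also yields DSs in all groups of small exponent (Section \ref{sect:RDS}).
 \item[(4)] We construct DSs in groups of large exponent by tiling a cyclic quotient (Section \ref{sect:central}) or a dihedral quotient (Section \ref{sect:inverted}).
\end{itemize}
Theorem \ref{thm:main} is deduced in Section \ref{sect:proof}, and Section \ref{sect:future} lists some open problems. No step depends on a computer calculation.

\section{Perfect subsets}
\label{sect:perfect}

From now on, all groups are finite $2$-groups. We write $g^h = h^{-1}gh$, and we often use the same letter for an element and its image in a quotient.

Let $z$ be a central involution of $P$. We calculate in the ring $\Z[P]/(1+z)$, where $z = -1$. We identify a subset with the sum of its elements and write $R \mapsto R^{(-1)}$ for the anti-automorphism induced by inversion. A nonempty union $S$ of cosets of $\gen{z}$ is \textit{$z$-perfect} if these cosets have a set of representatives $R$ with
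\[ RR^{(-1)} = |R| \quad \text{in } \Z[P]/(1+z). \]
Left and right translates of $z$-perfect sets are $z$-perfect, and a set that is $z$-perfect in a subgroup of $P$ is $z$-perfect in $P$. If $S = P$ and $|P| = 2n > 2$, then in $\Z[P]$ we have $RR^{(-1)}(1-z) = n(1-z)$ and $RR^{(-1)}(1+z) = nP$. Adding these shows that $R$ is an $(n,2,n,n/2)$-RDS relative to $\gen{z}$.

A subset $S$ of a group $G$ is \textit{perfect} if $S \times \gen{z}$ is $z$-perfect in $G \times \gen{z}$, where $z$ is a new involution. Equivalently, some $F = \sum_{g \in S} \pm g$ satisfies $FF^{(-1)} = |S|$ in $\Z[G]$. In particular, a group of order $2^{2m}$, $m \ge 1$, is a perfect subset of itself exactly when it contains a Hadamard DS, namely, the set of elements with coefficient $-1$. (We use the word ``perfect'' only in this sense.)

\subsection{Central four-subgroups}

Part (i) of the next lemma is a form of the Davis--Jedwab recursion \cite{DavisJedwab}; compare the signature sets of \cite{Applebaum}.

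\begin{lem}
\label{lem:split}
In (i) and (ii), let $S_1$ and $S_2$ be disjoint sets of equal size.
\begin{itemize}
 \item[(i)] Let $S_1, S_2$ be unions of cosets of a central four-subgroup $\gen{z,a}$ of $P$. If $S_1/\gen{a}$ is $z$-perfect in $P/\gen{a}$ and $S_2/\gen{az}$ is $z$-perfect in $P/\gen{az}$, then $S_1 \cup S_2$ is $z$-perfect in $P$.
 \item[(ii)] Let $S_1, S_2$ be unions of cosets of $\gen{a}$, where $a$ is a central involution of $G$. If $S_1/\gen{a}$ is perfect in $G/\gen{a}$ and $S_2$ is $a$-perfect in $G$, then $S_1 \cup S_2$ is perfect in $G$.
 \item[(iii)] If $S$ is $z$-perfect, $g^2 = z$, and $S \cap gS = \varnothing$, then $S \cup gS$ is $z$-perfect.
\end{itemize}
\end{lem}

\begin{proof}
For (i), lift the two sets of representatives to $R_1, R_2 \subseteq P$, each of size $n$, and put $R = R_1(1+a) + R_2(1+az)$. This is a set of representatives for $S_1 \cup S_2$. Since $1 + az = 1-a$ and $(1+a)(1-a) = 0$,
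\[ RR^{(-1)} = 2n(1+a) + 2n(1-a) = 4n = |R|. \]
Part (ii) is the case $P = G \times \gen{z}$ of (i), because $P/\gen{az} \cong G$ with $z \mapsto a$. Part (iii) holds because $(1+g)(1+g^{-1}) = 2$.
\end{proof}

\subsection{Noncentral four-subgroups}

Throughout this subsection, $A = \gen{z,a}$ is a normal four-subgroup of $P$ that is not central, and $C = C_P(A)$. Thus, $|P:C| = 2$, and $a^g = az = -a$ for $g \notin C$.

The matrix $F$ below comes from Golay's recursion \cite{Golay}. The point is that this recursion needs no commutativity, and that $1+a$ and $1-a$ allow the matrix to be placed inside the group ring. The closest precedents we know are the constructions for particular groups in \cite{DavisIiams, DavisSmith, LieblerSmith} and \cite[Section 4.4]{Applebaum}.

\begin{lem}
\label{lem:Golay}
Let $h_1, \dots, h_n \in C$, where $n \ge 0$, and let $p, q \in P \setminus C$. If
\[ S = \{1,p\}\{1,h_1\} \cdots \{1,h_n\} A \{1,q\} \]
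has $2^{n+4}$ elements, then $S$ is $z$-perfect.
\end{lem}

\begin{proof}
Index rows and columns by $\{0,1\}$, and define
\[ H = \begin{pmatrix} 1 & 1 \\ 1 & -1 \end{pmatrix}, \qquad
F = H \begin{pmatrix} 1 & 0 \\ 0 & h_1 \end{pmatrix} H \cdots H \begin{pmatrix} 1 & 0 \\ 0 & h_n \end{pmatrix} H. \]
Each entry $F_{ij}$ is a signed sum of the $2^n$ products $h_1^{e_1} \cdots h_n^{e_n}$ with $e_1, \dots, e_n \in \{0,1\}$, so it commutes with $a$. Multiplying $F$ by its conjugate transpose, one factor at a time, gives
\[ \sum_j F_{ij}F_{i'j}^{(-1)} = 2^{n+1}\delta_{ii'}. \]
Put $R = \sum_{i,j} p^i F_{ij}(1+a)q^j$. Since $-g = zg$, this is a set of representatives for the cosets of $\gen{z}$ in $S$. We have $(1+a)q^{\pm 1}(1+a) = q^{\pm 1}(1-a)(1+a) = 0$, so
\[ RR^{(-1)} = \sum_{i,i',j} p^i F_{ij}F_{i'j}^{(-1)} \cdot 2(1+a) p^{-i'} = 2^{n+2}\big((1+a) + (1-a)\big) = |R|. \qedhere \]
\end{proof}

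\begin{cor}
\label{cor:Golay}
Let $L$ be a normal subgroup of $P$ containing $A$.
\begin{itemize}
 \item[(i)] Suppose that $S = \{1,g_1\} \cdots \{1,g_n\}L$ has $2^n|L|$ elements, where $n \ge 1$. If $L \not\le C$, then $S$ is $z$-perfect. The same holds if $L \le C$, $n \ge 2$, $g_1, g_n \notin C$, and $g_2, \dots, g_{n-1} \in C$.
 \item[(ii)] Suppose that $P = \gen{L,x,t}$, that $t^2, (xt)^2 \in L$, and that $1, x, t, xt$ are distinct modulo $L$. Then, $\{1,x,t,xt\}L$ is $z$-perfect.
 \item[(iii)] If $P/A$ is not cyclic, then $P$ is $z$-perfect.
\end{itemize}
\end{cor}

\begin{proof}
A chain of subgroups from $A$ to $L \cap C$, each of index $2$ in the next, gives $L \cap C = \{1,h_1\} \cdots \{1,h_k\}A$ with no repetitions. If $L \le C$, move $\{1,g_n\}$ to the right of $L$ and apply Lemma \ref{lem:Golay}. Otherwise, $L = (L \cap C)\{1,q\}$ for some $q \in L \setminus C$. Replacing $g_i$ by $g_iq$ does not change $S$, so we may assume that $g_1 \notin C$ and $g_2, \dots, g_n \in C$. Lemma \ref{lem:Golay} applies again, proving (i).

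For (ii), put $s = xt$. Modulo $L$,
\[ \{1,x,t,s\} = \{1,s\}\{1,t\} = \{1,x\}\{1,t\} = \{1,s\}\{1,x\}. \]
If $L \le C$, then exactly two of $x,t,s$ lie outside $C$. Hence, (i) applies in all cases. For (iii), apply (ii) with $P/L \cong C_2 \times C_2$.
\end{proof}

\section{$2$-groups with a large cyclic subgroup}
\label{sect:structure}

We use two standard results \cite[Theorems 5.4.4 and 5.4.10]{Gorenstein}. A nonabelian $2$-group with a cyclic subgroup of index $2$ is modular, dihedral, semidihedral, or generalized quaternion. A $2$-group with no normal four-subgroup is cyclic, dihedral, semidihedral, or generalized quaternion. If there is a normal four-subgroup $B$, then every central involution $z$ lies in one: if $z \notin B$, adjoin to $z$ an involution of $B \cap Z(P)$.

We write $\Omega_k(P)$ for the \textit{set} $\{g \in P : g^{2^k} = 1\}$. Let $X = \gen{x}$ be a subgroup of index $2^b$ in $P$. Since $|\gen{g}X| \le |P|$,
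\begin{equation}
\label{eq:power}
 g^{2^b} \in X \quad \text{for all } g \in P.
\end{equation}
If $b \ge 1$, then $XX^g \ne P$, because no group is the product of two conjugate proper subgroups. Thus, $|X : X \cap X^g| \le 2^{b-1}$ for all $g$, and
\begin{equation}
\label{eq:core}
 \gen{x^{2^{b-1}}} \text{ is normal in } P.
\end{equation}
(This is an easy case of a theorem of Lucchini \cite{Lucchini}.)

Let $c \ge 2$. We say that $P$ has \textit{central type $(b,c)$} if it has exponent $2^c$ and has a subgroup $X = \gen{x}$ of order $2^c$ and index $2^b$ with $\Omega_2(X) \le Z(P)$. We say that $P$ has \textit{inverted type $(b,c)$} if it has a subgroup $P^+$ of index $2$ and central type $(b,c)$, and the elements outside $P^+$ invert $\Omega_2(X)$. In both cases, $w$ denotes the involution of $X$. A group of central type with $b \ge 1$ is noncyclic and has a central element of order $4$, so $w$ lies in a normal four-subgroup.

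\begin{lem}
\label{lem:quotients}
Let $P$ have central type $(b,c)$, and let $k \ge b$.
\begin{itemize}
 \item[(i)] If $a \ne w$ is a central involution, then $P/\gen{a}$ has central type $(b-1,c)$, and the preimage of $\Omega_k(P/\gen{a})$ is $\Omega_k(P)$.
 \item[(ii)] If $0 \le i \le \min(c-b-1, c-2)$, then $Z = \Omega_i(X)$ is normal, $P/Z$ has central type $(b,c-i)$, and the preimage of $\Omega_k(P/Z)$ is $\Omega_{k+i}(P)$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), $X$ embeds in the quotient. In (ii), $\Omega_{i+2}(X)$ is normal by \eqref{eq:core}. Each element of $P$ acts on it as a power congruent to $1$ modulo $4$, and so centralizes $\Omega_{i+2}(X)/Z$. The assertions about preimages, and hence about exponents, follow from \eqref{eq:power}.
\end{proof}

\begin{lem}
\label{lem:omega}
Let $P$ have central type $(b,c)$, where $c \ge b+2$.
\begin{itemize}
 \item[(i)] For $b \le k \le c$, the set $\Omega_k(P)$ is a characteristic subgroup of order $2^{b+k}$, and $P = \Omega_k(P)X$.
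 \item[(ii)] If $b \ge 1$ and $g \in \Omega_{b+1}(P)$, then $g^{2^{b-1}}$ is central in $\Omega_{b+1}(P)$.
\end{itemize}
\end{lem}

\begin{proof}
We use induction on $b$, the case $b = 0$ being clear. Let $b \ge 1$, and let $A$ be a normal four-subgroup containing $w$. By the two parts of Lemma \ref{lem:quotients}, $P/A$ has central type $(b-1,c-1)$.

Let $g \in \Omega_k(P)$. By \eqref{eq:power} for $P/A$, the element $g^{2^{k-1}}$ lies in $XA$. It has order at most $2$, so it lies in $\Omega_2(X)A \cong C_4 \times C_2$, and therefore in $A$. It follows that $\Omega_k(P)$ is the preimage of $\Omega_{k-1}(P/A)$, so it is a subgroup of order $2^{b+k}$. It meets $X$ in $2^k$ elements, which gives (i).

For (ii), put $h = g^{2^{b-1}}$. Then, $h \in XA$ and $h^2 \in \gen{w}$, so $h \in \Omega_2(X)A$. If $h \in X$, then $h$ is central. Otherwise, $P = \gen{g}X$ by counting, so $\Omega_{b+1}(P) = \gen{g}\Omega_{b+1}(X)$. Now, $\Omega_{b+1}(X) \le \gen{x^2}$ centralizes both $A$ and $X$, so both factors centralize $h$.
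\end{proof}

We call a group of order $2^{2r+1}$ \textit{admissible} if $r = 0$, or it has exponent at most $2^r$, or it has central type $(r,r+1)$.

\begin{lem}
\label{lem:half}
Let $P$ have central type $(r,r+1)$ and noncyclic center. Then, $K = \Omega_r(P)$ is a subgroup of index $2$, and $K/\gen{e}$ is admissible for every central involution $e$ of $P$.
\end{lem}

\begin{proof}
Let $a \ne w$ be a central involution. Then, $P/\gen{a}$ has central type $(r-1,r+1)$, and $K$ is the preimage of $\Omega_r(P/\gen{a})$. By Lemma \ref{lem:omega}(i), $K$ is a subgroup of index $2$. This suffices if $r = 1$. If $r \ge 2$ and $g \in K$, then Lemma \ref{lem:omega}(ii) shows that $g^{2^{r-2}}$ centralizes $K$ modulo $\gen{a}$. The same is true modulo $\gen{aw}$, so $g^{2^{r-2}} \in Z(K)$. Hence, $K/\gen{e}$ has exponent at most $2^{r-1}$ or has central type $(r-1,r)$.
\end{proof}

\section{RDSs in nonabelian $2$-groups}
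\label{sect:RDS}

In this section, we prove that an admissible group is $z$-perfect for every central involution $z$. This is the form in which Theorem \ref{thm:RDS} will be used later.

\begin{lem}
\label{lem:bad}
Let $Q$ have order $2^{2s+1}$ and exponent at most $2^{s+1}$, where $s \ge 2$. Suppose that $Q$ is not $z$-perfect, where $z$ is a central involution.
\begin{itemize}
 \item[(i)] The center of $Q$ is not cyclic.
 \item[(ii)] If $z$ lies in a cyclic subgroup of order $2^{s+1}$, then every normal four-subgroup containing $z$ is central.
 \item[(iii)] If $Q$ is not admissible, then it has cyclic subgroups of order $2^{s+1}$. They all contain the same subgroup $U(Q)$ of order $4$, and $U(Q)$ is not central.
\end{itemize}
\end{lem}

\begin{proof}
Any two cyclic subgroups of order $2^{s+1}$ meet nontrivially. If such subgroups exist, they therefore share an involution $w$, which is central. So, if $Z(Q)$ is cyclic or the hypothesis of (ii) holds, then $Q/\gen{z}$ has exponent at most $2^s$. In that case, $Q/A$ is noncyclic for each normal four-subgroup $A$ containing $z$, because $2^s < 2^{2s-1}$, and $A$ is central by Corollary \ref{cor:Golay}(iii). This proves (ii). It also proves (i), since $Q$ has no cyclic subgroup of index $2$, and so such an $A$ exists.

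For (iii), $Q$ has exponent $2^{s+1}$, and $\Omega_2(X)$ is noncentral for every cyclic $X$ of that order. Let $X$ and $Y$ be two such subgroups, and let $e \ne w$ be a central involution. Their images in $Q/\gen{e}$ have at least four elements in common, so $\Omega_2(X) \le Y\gen{e}$. Thus, $X$ and $Y$ both lie in the proper subgroup $C_Q(\Omega_2(X))$, which forces $|X \cap Y| \ge 4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RDS}]
Let $P$ be an admissible group of least order $2^{2r+1}$ that is not $z$-perfect for some central involution $z$. Clearly, $r \ge 1$. The center of $P$ is noncyclic, by Lemma \ref{lem:bad}(i) if $r \ge 2$, and because $P$ is $C_2^3$ or $C_4 \times C_2$ if $r = 1$. Fix a central four-subgroup $A = \{1,z,a_1,a_2\}$.

Call a subgroup $K$ of index $2$ containing $A$ \textit{$i$-bad} if $K/\gen{a_i}$ is not $z$-perfect. By Lemma \ref{lem:split}(i), applied to the two cosets of $K$, every such $K$ is $1$-bad or $2$-bad. By minimality, $K/\gen{a_i}$ is not admissible when $K$ is $i$-bad. Hence, $r \ge 2$, and Lemma \ref{lem:half} shows that $P$ does not have central type $(r,r+1)$. So, $P$ has exponent at most $2^r$.

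Suppose that $r = 2$. If $P/A$ has an element of order $4$, then that element and $A$ generate an abelian subgroup of index $2$. Otherwise, $P/A \cong \GF(2)^3$, and commutation induces a linear map $\bigwedge^2(P/A) \to A$ with nonzero kernel. Every element of $\bigwedge^2 \GF(2)^3$ has the form $g \wedge h$, so $A$ again lies in an abelian subgroup $K$ of index $2$. In either case, both groups $K/\gen{a_i}$ are admissible, a contradiction. Therefore, $r \ge 3$.

Let $K$ be $i$-bad. Lemma \ref{lem:bad} applies to $K/\gen{a_i}$ with $s = r-1$. The subgroup $U_K = U(K/\gen{a_i})$ is characteristic in $K/\gen{a_i}$, so it is normal in $P/\gen{a_i}$. Let $K^* \le P$ be the preimage of its centralizer. Then, $K^*$ has index $2$, differs from $K$, and contains $A$ and all elements of $K$ that have order $2^r$ modulo $\gen{a_i}$. The group $K^*/\gen{a_i}$ has central type $(r-1,r)$, so $K^*$ is not $i$-bad. Hence, $K^*$ is $(3-i)$-bad.

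We will use the following observation twice.
\begin{itemize}
 \item[$(\dagger)$] Let $K$ be $i$-bad, with $z \in U_K$. Let $\gen{u}$ be a normal subgroup of order $4$ in $P/\gen{a_i}$, where $u$ is a square and $u^2 = z$. Then, $\gen{u}$ and $U_K$ have the same centralizer in $K/\gen{a_i}$.
\end{itemize}
To see this, write $U_K = \gen{v}$. Being a square, $u$ lies in $K/\gen{a_i}$ and commutes with $v$. So, $\gen{z,uv}$ is a normal elementary abelian subgroup of order at most $4$, and it is central in $K/\gen{a_i}$ by Lemma \ref{lem:bad}(ii).

\smallskip
\textit{Step 1: some bad subgroup contains an element $x$ of order $2^r$ with $z \in \gen{x}$.}
Let $K$ be $i$-bad, let $j = 3-i$, and let $y \in K$ have order $2^r$ modulo $\gen{a_i}$. Put $u = y^{2^{r-2}}$, so that $u^2 \ne a_i$. We claim that $u^2 \in \{z,a_j\}$. If $u^2 \ne a_j$, then $y \in K^*$ has order $2^r$ modulo $\gen{a_j}$, so some $g \in K^*$ inverts $u$ modulo $\gen{a_j}$. Then, $u^{-1}u^g$ lies in both $u^2\gen{a_j}$ and $\gen{a_i}$. Hence, $u^2 \in A$, and $u^2 = z$.

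By symmetry, we may assume that there is a $1$-bad subgroup $K_1$. Then, $K_2 = K_1^*$ is $2$-bad, and $K_3 = K_2^*$ is $1$-bad. Choose corresponding elements $y_n \in K_n$ as above. If none of the groups $\gen{y_n}$ contains $z$, then their involutions are $a_2, a_1, a_2$, respectively. Since $y_2, y_3 \in K_3$, counting gives $K_3 = \gen{y_2}\gen{y_3}$. Now, $y_2$ centralizes $U_{K_1}$, so it centralizes $U_{K_3}$ by $(\dagger)$. So does $y_3$, and this contradicts Lemma \ref{lem:bad}(iii).

\smallskip
\textit{Step 2: a quotient of order $8$.}
Take $x$ as in Step 1 and put $u = x^{2^{r-2}}$. Note that $x$ has order $2^r$ modulo both $\gen{a_1}$ and $\gen{a_2}$. Let $B_i$ consist of the elements of $P$ that centralize $u$ modulo $\gen{a_i}$. Applying the operation $K \mapsto K^*$ twice to the subgroup of Step 1 produces $B_1$ and $B_2$, in some order. Hence, they are distinct subgroups of index $2$, $B_1$ is $2$-bad, $B_2$ is $1$-bad, and $u$ generates a normal subgroup of each $P/\gen{a_i}$.

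The group $B_1 \cap B_2 = C_P(u)$ has central type $(r-1,r)$, and its center contains $A$. By Lemma \ref{lem:half}, $W = \Omega_{r-1}(B_1 \cap B_2)$ is a subgroup of index $8$ in $P$. It contains $A$ and every square in $P$, but not $x$. In particular, $P/W \cong C_2^3$.

Let $\mathcal{K}$ be the set of subgroups of index $2$ that contain $W$ and do not contain $x$. Suppose that $K \in \mathcal{K}$ is $i$-bad, and let $y \in K$ have order $2^r$ modulo $\gen{a_i}$. The group $P/\gen{a_i}$ has order $2^{2r}$ and is not generated by two elements, so the images of $\gen{x}$ and $\gen{y}$ meet nontrivially. Together with $(\dagger)$, this gives
\begin{equation}
\label{eq:y}
 z \in U_K \quad \text{and} \quad y \in K \cap B_i.
\end{equation}

\smallskip
\textit{Step 3: for each $i$, there is a subgroup $J_i$, with $W < J_i < B_i$ and $x \notin J_i$, that lies in no $i$-bad member of $\mathcal{K}$.}
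By symmetry, take $i = 1$, and use bars for images modulo $\gen{a_1}$. Since $B_2$ is $1$-bad, $Z(\ol{B_2})$ is noncyclic, so it contains a four-subgroup $E$ that contains $z$ and is normal in $\ol{P}$. As $E$ centralizes $\ol{u}$, its preimage lies in $B_1 \cap B_2$. This preimage has exponent at most $4 \le 2^{r-1}$, so $E \le \ol{W}$.

Suppose that $E$ is not central in $\ol{P}$. Its centralizer is then $\ol{B_2}$, so $E$ is a noncentral normal subgroup of $\ol{K}$ for every $K \in \mathcal{K}$. By \eqref{eq:y} and Lemma \ref{lem:bad}(ii), no member of $\mathcal{K}$ is $1$-bad, and either choice of $J_1$ will do.

Suppose instead that $E$ is central. Then, $\ol{B_1}$ has central type $(r-1,r)$ and noncyclic center. Let $J_1$ be the preimage of $\Omega_{r-1}(\ol{B_1})$, which has index $2$ in $B_1$ by Lemma \ref{lem:half}. If $J_1 \le K \in \mathcal{K}$, then $K \cap B_1 = J_1$ has no element of order $2^r$ modulo $\gen{a_1}$. By \eqref{eq:y}, $K$ is not $1$-bad.

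\smallskip
Finally, $xW$ and the generators of $J_1/W$ and $J_2/W$ form a basis of $P/W$. So, $J_1J_2$ belongs to $\mathcal{K}$ and is neither $1$-bad nor $2$-bad. This contradiction completes the proof.
\end{proof}

\begin{cor}
\label{cor:small}
Let $|G| = 2^{2m}$, where $m \ge 1$. If $G$ has exponent at most $2^m$ or has central type $(m-1,m+1)$, then $G$ contains a Hadamard DS.
\end{cor}

\begin{proof}
The group $G \times \gen{z}$ is admissible.
\end{proof}

\section{DSs in groups of central type}
\label{sect:central}

For groups of larger exponent, we use perfect subsets that need not be cosets.

\begin{lem}
\label{lem:cyclic}
Let $P$ have central type $(b,c)$, where $c \ge b+2$, and suppose that $P$ has no cyclic quotient of order $2^c$. Let
\[ Y = \{1,x^{e_1}\} \cdots \{1,x^{e_n}\}, \]
where $n \ge 2$, $e_1$ and $e_n$ are odd, and the other $e_i$ are even. If $b+1 \le k \le c$ and $Y\Omega_k(P)$ consists of $2^n$ cosets of $\Omega_k(P)$, then $Y\Omega_k(P)$ is $w$-perfect.
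\end{lem}

\begin{proof}
We use induction on $b$. Since $P$ is not cyclic, $b \ge 1$, and there is a normal four-subgroup $A = \gen{w,a} \le \Omega_{k-1}(P)$. If $A$ is not central, then Corollary \ref{cor:Golay}(i) applies with $L = \Omega_k(P)$, because $L$ and $x$ generate $P$ and cannot both centralize $A$.

If $A$ is central, then $P/\gen{a}$ and $P/\gen{aw}$ satisfy the hypotheses with $b-1$ and $k-1$. By Lemma \ref{lem:quotients}(i) and induction, the image of $Y\Omega_{k-1}(P)$ in each of them is $w$-perfect. The set $Y\Omega_k(P)$ is the disjoint union of two right translates of $Y\Omega_{k-1}(P)$, so Lemma \ref{lem:split}(i) applies.
\end{proof}

\begin{thm}
\label{thm:central}
Let $G$ have order $2^{2m}$ and central type $(b,c)$, where $c \ge m+2$. If $G$ has no cyclic quotient of order $2^{m+2}$, then $G$ contains a Hadamard DS.
\end{thm}

\begin{proof}
Put $\ell = c-m-1 \ge 1$, so that $b = m-1-\ell$ and $c - b = 2\ell+2$. Since $G$ is not cyclic, $b \ge 1$. Let $Z_i = \Omega_i(X)$ and $L = \Omega_{m-1}(G)$. By Lemma \ref{lem:omega}, $G/L$ is generated by $x$ and has order $N = 2^{\ell+2}$. For $0 \le i \le \ell$, Lemma \ref{lem:quotients}(ii) shows that $G/Z_i$ has central type $(b,c-i)$ and that $L/Z_i = \Omega_{m-1-i}(G/Z_i)$.

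Let $q = N/2-1$, which is odd. For $1 \le i \le \ell$, define
\[ S_i = x^{2^{\ell+1-i}} \{1,x\}\{1,x^2\} \cdots \{1,x^{2^{\ell-i}}\}\{1,x^q\}L. \]
Thus, $S_i$ consists of the cosets $x^jL$ and $x^{j+q}L$ with $2^{\ell+1-i} \le j < 2^{\ell+2-i}$. As $i$ varies, $j$ runs through $2, \dots, N/2-1$, and $j+q$ runs through $N/2+1, \dots, N-2$. Hence, $G$ is partitioned by $S_1, \dots, S_\ell$ and
\[ S = \{1, x^{N/2}, x, x^{-1}\}L, \]
where $|S_i| = |G|/2^i$ and $|S| = |G|/2^\ell$.

Since $m-i \ge b+1$ and $c-i+1 \ge m+2$, Lemma \ref{lem:cyclic} shows that $S_i/Z_{i-1}$ is $z_i$-perfect in $G/Z_{i-1}$, where $\gen{z_i} = Z_i/Z_{i-1}$. If $S/Z_\ell$ is perfect, then Lemma \ref{lem:split}(ii) shows, for $i = \ell, \dots, 1$ in turn, that $(S \cup S_\ell \cup \dots \cup S_i)/Z_{i-1}$ is perfect. The case $i = 1$ is the theorem.

It remains to treat $S/Z_\ell$. We now work in $H = G/Z_\ell$, so that $L = \Omega_b(H)$ and $w$ is the involution in the image of $X$. The subgroup $M = \{1,x^{N/2}\}L = \Omega_{b+1}(H)$ has central type $(b,b+1)$. By \eqref{eq:power}, $M/\gen{w}$ has exponent $2^b$. It has order $2^{2b}$, so it is perfect by Corollary \ref{cor:small}. By Lemma \ref{lem:split}(ii), it suffices to show that $\{x^{-1},x\}L$, or equivalently $\{1,x^2\}L$, is $w$-perfect.

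Let $A = \gen{w,a} \le L$ be a normal four-subgroup of $H$. If $L$ does not centralize $A$, we apply Corollary \ref{cor:Golay}(i). Otherwise, $A$ is central in $\gen{L,x^2}$, which contains $M$. By Lemma \ref{lem:half} for $M$ and Theorem \ref{thm:RDS}, both $L/\gen{a}$ and $L/\gen{aw}$ are $w$-perfect. Lemma \ref{lem:split}(i), applied in $\gen{L,x^2}$, finishes the proof.
\end{proof}

\begin{ex}
Let $G = \gen{x,y : x^{32} = y^2 = 1,\ yxy = x^{17}}$, the last group of order $64$ to be settled \cite{LieblerSmith}. Here, $\ell = 1$, $N = 8$, $L = \gen{x^8,y}$, and $S_1 = \{x^2,x^3,x^5,x^6\}L$. With $h = x^8$ and $z = x^{16}$, the construction gives
\begin{align*}
 R &= (1+h)(1+y) + (1-h)(1+y)x^3 + x(1-h)(1+y) + x(1+h)(1+y)x^3,\\
 V &= (1+h)(1+y+x^4-x^4y) + (1-h)\big(x^{-1}(1+y) + x(1-y)\big).
\end{align*}
We have $RR^{(-1)} = 16$ when $z = -1$, and $VV^{(-1)} = 16$ when $z = 1$. Therefore, $F = (1-z)x^2R + (1+z)V$ satisfies $FF^{(-1)} = 64$, and all $64$ of its coefficients are $\pm 1$.
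\end{ex}

\section{DSs in groups of inverted type}
\label{sect:inverted}

In the next three lemmas, $P$ has inverted type $(b,c)$ with $c \ge b+2$. We write $\Omega_k = \Omega_k(P^+)$, fix $t \in P \setminus P^+$, and put
\[ T = \{1,x,t,xt\}. \]
For $b \le k \le c-1$, the subgroup $\Omega_k$ is normal in $P$, $P = \gen{\Omega_k,x,t}$, and $T\Omega_k$ consists of four cosets. In particular, $T\Omega_{c-1} = P$. If $s \notin P^+$, then $(s^2)^{2^b}$ lies in $X$ by \eqref{eq:power} and commutes with $s$, so it has order at most $2$. That is,
\begin{equation}
\label{eq:square}
 s^2 \in \Omega_{b+1} \quad \text{for all } s \in P \setminus P^+.
\end{equation}
Every central involution $a$ of $P$ lies in $P^+$, and $P/\gen{a}$ has inverted type $(b-1,c)$ if $a \ne w$.

An \textit{obstruction} for $P$ is a homomorphism $\pi$ from $P$ onto a dihedral or semidihedral group of order $2^{c+1}$ such that $\pi$ is injective on $X$ and $\pi(P^+) = \pi(X)$.

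\begin{lem}
\label{lem:noobstruction}
If $P$ has no obstruction, then $T\Omega_k$ is $w$-perfect for $b+1 \le k \le c-1$. In particular, $P$ is $w$-perfect.
\end{lem}

\begin{proof}
We use induction on $b$. If $b = 0$, then $P$ is neither abelian nor modular, since $t$ inverts $\Omega_2(X)$. Having no obstruction, it is generalized quaternion. In the chain
\[ \gen{w} \subset \gen{\Omega_1,t} \subset \gen{\Omega_2,t} \subset \dots \subset \gen{\Omega_k,t} \subset T\Omega_k, \]
each set is the disjoint union of its predecessor and a left translate of it by an element outside $X$. Such elements have square $w$, so Lemma \ref{lem:split}(iii) applies. (That generalized quaternion groups are $w$-perfect is a result of Ito; see \cite{CIKS}.)

Let $b \ge 1$. By \eqref{eq:square}, $P$ has exponent $2^c \le |P|/4$, so there is a normal four-subgroup $A = \gen{w,a}$. Since $x^2$ centralizes $A$ and $c \ge 3$, we have $A \le P^+$, so $A \le \Omega_{k-1}$. If $A$ is not central, we apply Corollary \ref{cor:Golay}(ii). If $A$ is central, then $P/\gen{a}$ and $P/\gen{aw}$ have no obstruction, so the image of $T\Omega_{k-1}$ in each is $w$-perfect by Lemma \ref{lem:quotients}(i) and induction. Now apply Lemma \ref{lem:split}(i) to the two right translates of $T\Omega_{k-1}$ that partition $T\Omega_k$.
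\end{proof}

\begin{lem}
\label{lem:twocosets}
Let $z \ne w$ be a central involution of $P$, and let $K = \Omega_{b+1}$. If $\gen{K,s}/\gen{zw}$ is $z$-perfect for some $s \in \{t,xt\}$, then $TK$ is $z$-perfect.
\end{lem}

\begin{proof}
Note that $b \ge 1$. Use bars for images modulo $\gen{w}$, and let $v$ be the involution of $\ol{X}$. Then, $\gen{z,v}$ is a central four-subgroup of $\ol{P}$. By Lemmas \ref{lem:quotients}(ii) and \ref{lem:omega}, $M = \ol{\Omega_{b+2}}$ has central type $(b,b+1)$, and $\Omega_b(M) = \ol{K}$. By Lemma \ref{lem:half} and Theorem \ref{thm:RDS}, $\ol{K}/\gen{v}$ and $\ol{K}/\gen{vz}$ are $z$-perfect. By Lemma \ref{lem:split}(i), the union of any two distinct cosets of $\ol{K}$ is therefore $z$-perfect in $\ol{P}$. Since $TK$ is the disjoint union of $\gen{K,s} = K \cup sK$ and two other cosets of $K$, the result follows from Lemma \ref{lem:split}(i) for $\gen{z,w}$.
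\end{proof}

\begin{lem}
\label{lem:last}
If $c \ge b+3$ and $P$ has no dihedral quotient of order $2^{c+1}$, then $T\Omega_{b+2}$ is perfect.
\end{lem}

\begin{proof}
Take a counterexample with $b$ minimal, and let $s$ range over $\{t,xt\}$. We begin with two observations.
\begin{itemize}
 \item[(a)] The group $\gen{\Omega_{b+2},s}$ is not $w$-perfect.
 \item[(b)] If $a \ne w$ is a central involution of $P$, then $T\Omega_{b+1}$ is not $a$-perfect.
\end{itemize}
Here, (a) follows from Lemma \ref{lem:twocosets} for $P \times \gen{z}$, which has inverted type $(b+1,c)$. For (b), the set $T\Omega_{b+1}/\gen{a}$ is perfect by minimality, and $T\Omega_{b+2}$ is partitioned by two right translates of $T\Omega_{b+1}$. So, (b) follows from Lemma \ref{lem:split}(ii).

The group in (a) has inverted type $(b,b+2)$, so it has an obstruction by Lemma \ref{lem:noobstruction}. For $a$ as in (b), Lemma \ref{lem:twocosets} shows that $\gen{\Omega_{b+1},s}/\gen{aw}$ is not $a$-perfect. This group has inverted type $(b-1,b+1)$, and $a = w$ in it, so it too has an obstruction. Consequently:
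\begin{itemize}
 \item[(c)] For each $s$ and each central involution $a$ of $P$, there are $k \in \{b+1,b+2\}$ and a homomorphism $\pi_{s,a}$ from $\gen{\Omega_k,s}$ onto a dihedral or semidihedral group of order $2^{k+1}$, such that $\pi_{s,a}(\Omega_k)$ is cyclic of order $2^k$ and $\pi_{s,a}(a) \ne 1$.
\end{itemize}
Let $R_s$ be the intersection of $\Omega_{b+1}$ with the kernels of the maps $\pi_{s,a}$, as $a$ varies. Then, $R_s$ contains no central involution of $P$, and hence no nontrivial normal subgroup of $P$. It does contain the commutator subgroup of $\Omega_{b+1}$, and it contains $gg^s$ for every $g \in \Omega_b$. Thus, $\Omega_{b+1}$ is abelian, and $\Omega_1$ is an elementary abelian normal subgroup of $P$.

We claim that $\Omega_1 \le Z(P)$. If not, then $b \ge 1$, and there is an $e \in \Omega_1 \setminus Z(P)$ that is central modulo $\Omega_1 \cap Z(P)$. The map $g \mapsto [e,g]$ is a homomorphism from $P$ onto a nontrivial subgroup $E$ of $\Omega_1 \cap Z(P)$. Its kernel contains $\Omega_{b+1}$, so $|E| \le 4$. There are three cases.
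\begin{itemize}
 \item If $E = \gen{w}$, then one of the two choices of $s$ does not centralize $\gen{w,e}$. By \eqref{eq:square}, $\gen{\Omega_{b+2},s}/\Omega_{b+1}$ is noncyclic, so Corollary \ref{cor:Golay}(iii) contradicts (a).
 \item If $E = \gen{a}$ with $a \ne w$, then Corollary \ref{cor:Golay}(ii), with $A = \gen{a,e}$ and $L = \Omega_{b+1}$, contradicts (b).
 \item If $|E| = 4$, write $E = \gen{a,a'}$ with $a \ne w$. Applying \eqref{eq:square} to $P/\gen{a}$ gives $t^2, (xt)^2 \in \Omega_b$. In each of $P/\gen{a'}$ and $P/\gen{aa'}$, the image of $\gen{a,e} \le \Omega_b$ is a noncentral normal four-subgroup. So, the image of $T\Omega_b$ is $a$-perfect by Corollary \ref{cor:Golay}(ii). By Lemma \ref{lem:split}(i), $T\Omega_{b+1}$ is $a$-perfect, contradicting (b).
\end{itemize}
This proves the claim, and it follows that $R_s = 1$ for both $s$.

Hence, $t$ and $xt$ both invert $\Omega_b$, so $x$ centralizes $\Omega_b$ and $P^+ = \Omega_bX$ is abelian. The element $f = xx^t = (xt)^2t^{-2}$ lies in $\Omega_{b+1}$ and commutes with $t$. Its square is both fixed and inverted by $t$, so $f^4 = 1$, and $t$ inverts $x^4$. Since $c \ge b+3$, we have $\Omega_{b+1} \le \Omega_b\gen{x^4}$, so each $s$ inverts $\Omega_{b+1}$. By \eqref{eq:square}, $s^4 = 1$. Therefore, $f^2 = 1$, and each $s$ inverts $\Omega_b\gen{x^2}$, which contains $\Omega_{b+2}$.

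It follows that none of the images in (c) is semidihedral. They are all dihedral, so $s^2 \in R_s = 1$ for both $s$, and $f = 1$. Thus, $t$ is an involution that inverts $P^+$. Since $x$ has maximal order in the abelian group $P^+$, we may write $P^+ = X \times N$. Then, $P/N$ is dihedral of order $2^{c+1}$, a contradiction.
\end{proof}

\begin{thm}
\label{thm:inverted}
Let $G$ have order $2^{2m}$ and inverted type $(b,c)$, where $c \ge m+1$. If $G$ has no dihedral quotient of order $2^{m+2}$, then $G$ contains a Hadamard DS.
\end{thm}

\begin{proof}
Put $\ell = c-m-1 \ge 0$. Since $b+c+1 = 2m$, we have $c-b = 2\ell+3$. For $0 \le i \le \ell$, let
\[ Z_i = \Omega_i(X), \qquad L_i = \Omega_{c-1-i}(G^+). \]
By \eqref{eq:core}, $\Omega_{i+2}(X)$ is normal in $G$, and $t$ acts on it as a power congruent to $-1$ modulo $4$. By Lemma \ref{lem:quotients}(ii), $G/Z_i$ therefore has inverted type $(b,c-i)$. We show by descending induction on $i$ that $TL_i/Z_i$ is perfect. As $TL_0 = G$, this will prove the theorem.

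For $i = \ell$, we have $L_\ell/Z_\ell = \Omega_{b+2}(G^+/Z_\ell)$ and $c - \ell = m+1 \ge b+3$, so Lemma \ref{lem:last} applies.

Now, let $1 \le i \le \ell$, and suppose that $TL_i/Z_i$ is perfect. The group $G/Z_{i-1}$ has no obstruction, because a dihedral or semidihedral group of order $2^{c-i+2} \ge 2^{m+3}$ has a dihedral quotient of order $2^{m+2}$. Moreover, $L_i/Z_{i-1} = \Omega_{c-2i}(G^+/Z_{i-1})$, where $b+3 \le c-2i \le c-i$. By Lemma \ref{lem:noobstruction}, $TL_i/Z_{i-1}$ is $z_i$-perfect, where $\gen{z_i} = Z_i/Z_{i-1}$. Two right translates of $TL_i$ partition $TL_{i-1}$, so $TL_{i-1}/Z_{i-1}$ is perfect by Lemma \ref{lem:split}(ii).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sect:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Mann's theorem, $D$ has Hadamard parameters. Conditions (i) and (ii) are necessary by the theorems of Turyn and Dillon stated in the introduction.

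Conversely, assume (i) and (ii). Since we may take complements, it is enough to find a Hadamard DS in $\calG$. Let $X$ be a cyclic subgroup of $\calG$ of maximal order $2^c$. If $c \le m$, we apply Corollary \ref{cor:small}. If $c \ge m+1$, then $\Omega_2(X)$ is normal by \eqref{eq:core}. If it is central, then $\calG$ has central type $(2m-c,c)$, and we apply Corollary \ref{cor:small} when $c = m+1$ and Theorem \ref{thm:central} when $c \ge m+2$. If it is not central, then its centralizer has index $2$. In that case, $\calG$ has inverted type $(2m-c-1,c)$, and we apply Theorem \ref{thm:inverted}.
\end{proof}

\begin{rem}
Theorem \ref{thm:main} cannot be obtained by applying \cite[Theorem 1.1]{SDPS} to abelian groups. Let $G$ be an abelian group of order $2^{2m}$ with a Hadamard DS, so that its exponent $2^e$ is at most $2^{m+1}$. Then, $\Aut(G) \ltimes G$ acts faithfully by automorphisms on $M = G \oplus \Z/2^e\Z$. A $2$-element acts on $M/2M$, which has dimension at most $2m+1$, with order at most $4m$. An automorphism that is trivial on $M/2M$ has order dividing $2^{e-1}$. Hence, every group reached from $G$ has exponent at most $4m \cdot 2^m$. For large $n$, this already excludes the groups of order $2^{4n+2}$ and exponent $2^{3n+2}$ in \cite{DavisIiams}.
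\end{rem}

\section{Future Work}
\label{sect:future}

We close with three problems that are not settled here.

\begin{itemize}
 \item[(1)] The hypotheses of Theorem \ref{thm:RDS} are not necessary, as Corollary \ref{cor:Golay}(iii) and Lemma \ref{lem:noobstruction} show. Determine all pairs $(P,z)$ for which $P$ is $z$-perfect.
 \item[(2)] Our constructions give no control over inverses. Which $2$-groups contain a reversible Hadamard DS? An answer would give an analogue of Theorem \ref{thm:main} for the corresponding PDSs.
 \item[(3)] Lemma \ref{lem:Golay} uses a forbidden subgroup of order $2$. Is there a version for larger forbidden subgroups, or for odd primes, that yields DSs in the McFarland and Davis--Jedwab families with a wide range of Sylow subgroups?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Applebaum}
T.~Applebaum, J.~Clikeman, J.~A. Davis, J.~F. Dillon, J.~Jedwab, T.~Rabbani, K.~Smith, and W.~Yolland.
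Constructions of difference sets in nonabelian 2-groups.
{\em Algebra Number Theory}, 17(2):359--396, 2023.

\bibitem{CIKS}
J.~R. Cho, N.~Ito, P.~S. Kim, and H.-S. Sim.
Hadamard 2-groups with arbitrarily large derived length.
{\em Australas. J. Combin.}, 16, 1997.

\bibitem{DavisIiams}
J.~A. Davis and J.~E. Iiams.
Hadamard difference sets in nonabelian 2-groups with high exponent.
{\em J. Algebra}, 199(1):62--87, 1998.

\bibitem{DavisJedwab}
J.~A. Davis and J.~Jedwab.
A unifying construction for difference sets.
{\em J. Combin. Theory Ser. A}, 80(1):13--78, 1997.

\bibitem{DavisSmith}
J.~A. Davis and K.~Smith.
A construction of difference sets in high exponent 2-groups using representation theory.
{\em J. Algebraic Combin.}, 3(2):137--151, 1994.

\bibitem{Dillon}
J.~F. Dillon.
Variations on a scheme of McFarland for noncyclic difference sets.
{\em J. Combin. Theory Ser. A}, 40(1):9--21, 1985.

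\bibitem{Drisko}
A.~A. Drisko.
Transversals in row-Latin rectangles.
{\em J. Combin. Theory Ser. A}, 84(2):181--195, 1998.

\bibitem{Golay}
M.~J.~E. Golay.
Complementary series.
{\em IRE Trans. Inform. Theory}, 7(2):82--87, 1961.

\bibitem{Gorenstein}
D.~Gorenstein.
{\em Finite groups}.
Chelsea, New York, second edition, 1980.

\bibitem{HMW}
S.~Huczynska, S.~McCartney, and C.~Williams.
Transfer of difference structures: a new semidirect product framework.
\url{https://arxiv.org/abs/2609.18897}, 2026.

\bibitem{Kraemer}
R.~G. Kraemer.
Proof of a conjecture on Hadamard 2-groups.
{\em J. Combin. Theory Ser. A}, 63(1):1--10, 1993.

\bibitem{LieblerSmith}
R.~A. Liebler and K.~W. Smith.
On difference sets in certain 2-groups.
In {\em Coding theory, design theory, group theory}, pages 195--212. Wiley, New York, 1993.

\bibitem{Lucchini}
A.~Lucchini.
On the order of transitive permutation groups with cyclic point-stabilizer.
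{\em Rend. Lincei Mat. Appl.}, 9(4):241--243, 1998.

\bibitem{Mann}
H.~B. Mann.
Difference sets in elementary Abelian groups.
{\em Illinois J. Math.}, 9:212--219, 1965.

\bibitem{SDPS}
E.~Swartz, J.~A. Davis, J.~Polhill, and K.~W. Smith.
Combinatorial transfer: a new method for constructing infinite families of nonabelian difference sets, partial difference sets, and relative difference sets.
\url{https://arxiv.org/abs/2407.18385}, 2024.

\bibitem{Turyn}
R.~J. Turyn.
Character sums and difference sets.
{\em Pacific J. Math.}, 15:319--346, 1965.

\end{thebibliography}

\end{document}
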